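# Generic braids in every Cayley graph: ultra summit sets, centralizers and growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** González-Meneses and Valladares proved that a generic braid has a minimal ultra summit set when braids are counted using Garside's generators. We prove this, with an exponential rate, for every finite generating set of every irreducible Artin–Tits group of spherical type and rank at least two. We find the exact size of the generic ultra summit set and show that the generic centralizer is generated by the element itself and the centre. For braids this gives a centralizer algorithm of linear generic-case complexity. The method also shows that every finitely generated acylindrically hyperbolic group has purely exponential growth for every finite generating set.

## 1. Introduction

For a group with a finite symmetric generating set $S$, let $\mathbf B_S(l)$ be the ball of radius $l$. A property is *exponentially generic* if it fails for a proportion at most $C\theta^l$ of $\mathbf B_S(l)$, for some constants $C$ and $\theta<1$. We write $Z(x)$ for the centralizer of $x$. In a Garside group, $\ell(x)$, $\ell_s(x)$ and $USS(x)$ denote the canonical length, the summit length and the ultra summit set. These are recalled in Section 4.

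### Known results

Let $S$ consist of the simple braids in $B_n$ and their inverses. Building on Caruso–Wiest [CaW], González-Meneses and Valladares [GV] proved that having a minimal ultra summit set is exponentially generic. They described the centralizer of such a braid in three cases, in terms of a cycling orbit. They also computed it with generic-case complexity $O(r^2n^4\log n)$, where $r=\ell(x)$. Cumplido, González-Meneses and Silvero [CGS] deduced a root extraction algorithm of generic-case complexity $O(r(r+n)n^3\log n)$. These proofs count normal forms, so they depend on this choice of $S$.

For arbitrary generating sets, Choi [Ch] proved that loxodromic WPD elements are generic in acylindrically hyperbolic groups. Ding and Yang [DY2] proved that they are exponentially generic, with linear translation length. These results apply to irreducible spherical Artin–Tits groups modulo their centres [CW], but they do not determine ultra summit sets or exact centralizers. For random walks, generic centralizers are described in [MT].

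*Purely exponential growth* means $|\mathbf B_S(l)|\asymp\lambda^l$. It was known when the Cayley graph has a strongly contracting element [Ya]. It is stated as open for mapping class groups and $\mathrm{Out}(F_n)$ in [Ch], and for acylindrically hyperbolic groups in [DY2]. The upper bounds in [DY1] are $\lambda^{l+o(l)}$ in general, with an effective error term, and $l^d\lambda^l$ for mapping class groups.

### New results

Let $A$ be an irreducible Artin–Tits group of spherical type and rank at least 2, with its classical Garside structure. Its centre is $\langle\Delta^e\rangle$ with $e\in\{1,2\}$. For $A=B_n$, $n\ge3$, we have $e=2$.

**Theorem A.** *For every finite symmetric generating set $S$ of $A$ there are $c,C>0$ and $\theta<1$ such that all but a proportion $C\theta^l$ of the elements $x\in\mathbf B_S(l)$ satisfy the following.*

1. *$USS(x)$ is minimal.*
2. *$|USS(x)|=e\,\ell_s(x)$, and $\ell_s(x)\ge cl$.*
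3. *$Z(x)=\langle x\rangle\times\langle\Delta^e\rangle$. In particular, $x$ is not a proper power.*

This covers, for example, Artin's generators of $B_n$. Parts 2 and 3 sharpen [GV] even for Garside's generators.

**Theorem B.** *There is an algorithm which takes $x\in B_n$ ($n\ge3$) in left normal form, with $\ell(x)=r$, and outputs generators of $Z(x)$. For every finite symmetric generating set $S$ there are $C$ and $\theta<1$ such that, after a precomputation depending only on $n$, it runs*

- *in time $O(rn\log n)$ on all but a proportion $C\theta^{\sqrt l}$ of $\mathbf B_S(l)$;*
- *in time $O(r^2n\log n)$ on all but a proportion $C\theta^{l}$ of $\mathbf B_S(l)$.*

Thus the generic-case complexity drops from $O(r^2n^4\log n)$ to $O(rn\log n)$.

**Theorem C.** *Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$, and let $K$ be its maximal finite normal subgroup.*

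1. *There are $\lambda>1$ and $C$ with $\lambda^l\le|\mathbf B_S(l)|\le C\lambda^l$ for all $l$.*
2. *The property $Z(g)\subseteq\langle g\rangle K$ is exponentially generic.*

Part 1 answers the growth questions above. Ding and Yang [DY2] show that, for these groups, purely exponential growth implies transcendence of the conjugacy growth series, which was conjectured by Antolín and Ciobanu. Part 1 removes that hypothesis from their result.

### Method and credits

We isolate a structure shared by Garside normal forms and projection complexes, and do all the counting in that setting. Several ingredients have precedents.

- Our gates are modelled on the blocking braids of [CaW] and the special elements of [CW]. Lemma 4.1 is close to connectivity results in [GT].
- The function $q$ below is a Brooks-type quasi-cocycle; compare [HO].
- Lemma 2.3 is a version of Yang's extension lemma [Ya].
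- The averaging in Theorem 3.2 is the idea of Hutchcroft's Tauberian lemma [Hu, Lemma 3.4].
- Lemma 3.3, Proposition 3.4 and Step 2 of Proposition 3.5 are analogues of the recurrence, anchored length, growth gap and conjugacy shortening results of [DY2]. We prove the versions we need and use no result of [DY1, DY2].

## 2. Legal paths and gates

Let a group $\Gamma$ act on a simplicial graph with vertex set $V$, not necessarily locally finite. A *turn* is a path $(u,v,w)$ of length two, where $u=w$ is allowed. Suppose some turns are declared *legal*, invariantly under $\Gamma$ and under reversal. A path is legal if all its turns are. We require:

**(L)** Any two vertices $x,y$, possibly equal, are joined by exactly one legal path $[x,y]$.

Then legal paths have no repeated vertices, and $[x,y]\cap[x,z]$ is a common initial segment. If one legal path ends with a subpath of positive length with which another begins, the two merge into a legal path.

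For a legal path $\alpha=[u,v]$ of positive length, let $\bar\alpha$ be its reverse, and put
$$H(\alpha)=\{z\in V:\ [u,z]\text{ begins with the first edge of }\alpha\}.$$
A *gate structure* consists of the data above and a legal path $\beta$ of length $k\ge1$ such that:

**(G1)** $H(\beta)\cup H(\bar\beta)=V$.

**(G2)** Some legal path contains edge-disjoint translates of $\beta,\bar\beta,\beta,\beta,\bar\beta$, in this order.

**(G3)** Only the identity of $\Gamma$ fixes every vertex of $\beta$.

The *gates* are the oriented paths in $\Omega=\Gamma\beta\cup\Gamma\bar\beta$. Every gate satisfies (G1), and $\Gamma$ acts freely on $\Omega$.

Let $M(x,y)$ be the set of gates that are oriented subpaths of $[x,y]$, listed in order of position. The gates common to $M(x,y)$ and $M(x,z)$ form an initial part of both lists. Put
$$q(x,y)=\sum_{\alpha\in M(x,y)}(\mathbf 1_\alpha-\mathbf 1_{\bar\alpha})\in\ell^1(\Omega).$$
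Let $\|\cdot\|$ be half the $\ell^1$ norm, so that $\|q(x,y)\|=|M(x,y)|$. Set $D=6k$.

**Lemma 2.1.** *Let $x,y,z\in V$.*

(a) *If $[u,v]\in M(x,y)$, then $u\in[x,z]$ or $v\in[z,y]$.*

(b) *All but at most $2k$ gates of $M(x,y)$ belong to $M(x,z)\cup M(z,y)$.*

(c) $\|q(x,y)-q(x,z)-q(z,y)\|\le D$.

*Proof.* (a) If $z\in H([u,v])$, then $[x,u]$ followed by $[u,z]$ is legal, so $u\in[x,z]$. Otherwise $z\in H([v,u])$, and symmetrically $v\in[z,y]$.

(b) At most $k$ gates of $M(x,y)$ start in $[x,y]\cap[x,z]$ without being contained in it. At most $k$ end in $[x,y]\cap[z,y]$ without being contained in it. Now apply (a).

(c) Orient the triangle $xyz$ cyclically. If an unoriented gate lies on two sides, it lies in the common segment issuing from their common corner. It is therefore traversed in opposite directions, and its contributions cancel. It follows also that no gate lies on all three sides. By (b), at most $6k$ unoriented gates lie on exactly one side. ∎

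An *axis* of $g\in\Gamma$ is a bi-infinite legal path $(v_i)$, considered up to a shift of indices, with $gv_i=v_{i+t}$ for all $i$ and some $t>0$. We call $t$ its *period*.

**Lemma 2.2.** *Suppose $g$ has an axis $\Lambda$ containing a gate. Then $\Lambda$ is the only axis of $g$. Moreover $Z(g)$ is the group of all elements acting on $\Lambda$ by a shift. This group acts faithfully on $\Lambda$ and is infinite cyclic.*

*Proof.* Let $\Lambda'$ be an axis of $g$, and take $x\in\Lambda$ and $y\in\Lambda'$. Then $|M(x,g^ix)|\to\infty$ as $i\to\infty$. By Lemma 2.1(b), all but $4k+2|M(x,y)|$ of these gates lie in $M(y,g^iy)$. Hence $\Lambda$ and $\Lambda'$ share a vertex $v$. Both are then the concatenation of the paths $[g^iv,g^{i+1}v]$.

If $h$ commutes with $g$, then $h\Lambda$ is an axis of $g$, so $h$ shifts $\Lambda$. By (G3), the group of elements shifting $\Lambda$ embeds in $\mathbb Z$. It contains $g$, so it centralizes $g$. ∎

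Fix $o\in V$. For $g,h\in\Gamma$ write $M(g,h)=M(go,ho)$, $q(g,h)=q(go,ho)$ and $N(g)=|M(1,g)|$. Then
$$N(g^{-1})=N(g),\qquad N(gh)\le N(g)+N(h)+D. \tag{1}$$

**Lemma 2.3.** *There is a finite set $F\subset\Gamma$ such that for all $g,h\in\Gamma$ there are $a,b\in F$ with $ga\beta\in M(1,gabh)$.*

*Proof.* Translate the path in (G2) so that its third marked gate is $\beta=[u,v]$. Write the last two as $b_1\beta$ and $b_2\bar\beta$. By (G1), every $z\in V$ satisfies $b_1z\in H(b_1\beta)$ or $b_2z\in H(b_2\bar\beta)$. So for some $b\in\{b_1,b_2\}$, the path $[u,bz]$ begins with $\beta$.

Symmetrically, the first two gates give elements $a_1,a_2$ such that, for every $y\in V$ and some $a\in\{a_1,a_2\}$, the path $[a^{-1}y,v]$ ends with $\beta$. Merging the two paths gives $\beta\in M(a^{-1}y,bz)$. Take $y=g^{-1}o$ and $z=ho$, and translate by $ga$. ∎

## 3. Counting in an arbitrary word metric

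In this section $\Gamma$ is a finitely generated group of exponential growth with a gate structure. Let $S$ be any finite symmetric generating set, with word length $|\cdot|$. The constants $C$ and $\theta\in(0,1)$ may change from line to line.

Let $\nu_l$ be the number of elements of length $l$. Since $\nu_{i+j}\le\nu_i\nu_j$, the limit $\lambda=\lim\nu_l^{1/l}>1$ exists and $\nu_l\ge\lambda^l$.

Put $c_0=D+\max_{s\in S}N(s)$. Lemma 2.1(b) and induction on $|g^{-1}h|$ give
$$|M(1,g)\setminus M(1,h)|\le c_0|g^{-1}h|,\qquad\text{and in particular}\quad N(g)\le c_0|g|. \tag{2}$$

### Purely exponential growth

**Proposition 3.1.** *There is $C_1\ge1$ such that, for all $t\ge0$,*
$$W(t):=\sum_{N(g)\le t}\lambda^{-|g|}\le C_1(t+1).$$

*Proof.* For $\mu\in(\lambda,\lambda+1]$ put $W_\mu(t)=\sum_{N(g)\le t}\mu^{-|g|}$. This is a bounded function of $t$, because $\mu>\lambda$.

To each pair $(g,h)$ with $N(g),N(h)\le t$, assign an element $w=gabh$ as in Lemma 2.3. By (1), there is a constant $c_1\ge1$ with
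$$|w|\le|g|+|h|+c_1,\qquad N(w)\le2t+c_1.$$
Since $\Gamma$ acts freely on $\Omega$, the pair $(g,h)$ is determined by $w$, $a$, $b$ and the gate $ga\beta\in M(1,w)$. Thus each $w$ comes from at most $|F|^2(2t+c_1)$ pairs. With $c_2=2|F|^2(\lambda+1)^{c_1}$, we get
$$W_\mu(t)^2\le c_2(t+c_1)\,W_\mu(2t+c_1).$$
So the bounded function $u(t)=W_\mu(t)/(2c_2(t+c_1))$ satisfies $u(t)^2\le u(2t+c_1)$. This forces $\sup u\le1$. Hence $W_\mu(t)\le2c_2(t+c_1)$, with constants independent of $\mu$. Let $\mu$ decrease to $\lambda$. ∎

**Theorem 3.2.** *We have $\lambda^l\le\nu_l\le|\mathbf B_S(l)|\le C\lambda^l$ for all $l$.*

*Proof.* Put $a_i=\nu_i\lambda^{-i}$. By (2) and Proposition 3.1, $\sum_{i=0}^la_i\le C_1(c_0l+1)$. For $0\le i\le l$, submultiplicativity gives
$$\sqrt{a_l}\le\sqrt{a_ia_{l-i}}\le\tfrac12(a_i+a_{l-i}).$$
Averaging over $i$ yields $\sqrt{a_l}\le C_1c_0$. Since $\lambda>1$, summing over spheres gives the bound for balls. ∎

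### Most elements cross many gates

A *geodesic* is a sequence $p_0,\dots,p_l$ in $\Gamma$ with $|p_i^{-1}p_j|=|i-j|$. If $Q\subset\Omega$ is finite, freeness of the action gives an integer $R=R(Q)\ge0$ such that
$$pQ\cap p'Q\ne\emptyset\ \Longrightarrow\ |p^{-1}p'|\le R. \tag{3}$$

**Lemma 3.3.** *For every $\eta>0$ there are a finite nonempty set $Q\subset\Omega$ and a constant $C_\eta$ such that every geodesic $p_0,\dots,p_l$ satisfies the following.*

(a) *All but at most $\eta l$ gates of $M(p_0,p_l)$ lie in $\bigcup_ip_iQ$.*

(b) *For all integers $0=t_0\le\dots\le t_m=l$,*
$$\sum_{j=1}^m|M(p_{t_{j-1}},p_{t_j})|\le|M(p_0,p_l)|+\eta l+C_\eta m.$$

*Proof.* Fix an integer $L\ge2D/\eta$. Let $Q$ consist of $\beta$, the gates in $M(1,g)$ for $|g|\le L$, and their reverses. A *block* is an interval $[i,i']$ with $0<i'-i\le L$, and its *term* is $q(p_i,p_{i'})$. This term is supported in $p_iQ$ and has norm at most $c_0L$.

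(a) Assume $l>0$ and cut $[0,l]$ into $\lceil l/L\rceil$ blocks. By Lemma 2.1(c), $q(p_0,p_l)$ differs from the sum of their terms by norm at most $Dl/L\le\eta l$. Each gate of $M(p_0,p_l)$ outside $\bigcup_ip_iQ$ contributes 1 to that norm.

(b) Cut each $[t_{j-1},t_j]$ into blocks, using at most $l/L+m$ blocks in total. From the $j$th interval, discard the blocks starting at a time at most $t_{j-1}+R$. There are at most $R+1$ of these. Let $\phi_j$ be the sum of the terms of its remaining blocks. By (3), the $\phi_j$ have disjoint supports, so $\sum\|\phi_j\|=\|\sum\phi_j\|$.

Put $E=D(l/L+m)+m(R+1)c_0L$. Lemma 2.1(c) gives
$$\sum_j\|q(p_{t_{j-1}},p_{t_j})-\phi_j\|\le E,\qquad\Big\|q(p_0,p_l)-\sum_j\phi_j\Big\|\le E.$$
So the sum in (b) is at most $|M(p_0,p_l)|+2E$. Take $C_\eta=2D+2(R+1)c_0L$. ∎

From now on, fix $\varepsilon=1/(4C_1\exp3)$.

**Proposition 3.4.** *At most $C\theta^l\lambda^l$ elements $g$ of length $l$ have $N(g)\le\varepsilon l$.*

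*Proof.* Let $X_l$ be the set of these elements. Use Lemma 3.3 with $\eta=\varepsilon$, and choose an integer $T$ with $\rho:=\varepsilon T\ge\max(1,C_\varepsilon)$. Put $m=\lfloor l/T\rfloor$.

For each $g\in X_l$, fix a geodesic from $1$ to $g$. Cut it at integer times $t_j\in((j-1)T,jT]$ for $j=1,\dots,m$. There are $T^m$ ways to do this. Each gives a factorization $g=h_1\cdots h_{m+1}$ with $\sum|h_j|=l$, and the tuple $(h_j)$ determines both $g$ and the cuts. By Lemma 3.3(b),
$$\sum_jN(h_j)\le2\varepsilon l+C_\varepsilon(m+1)\le3\rho(m+1).$$
Consequently
$$|X_l|\,T^m\lambda^{-l}\exp(-3(m+1))\le\Big(\sum_{h\in\Gamma}\lambda^{-|h|}\exp(-N(h)/\rho)\Big)^{m+1}.$$
By Proposition 3.1, the inner sum is
$$\frac1\rho\int_0^\infty W(t)\exp(-t/\rho)\,dt\le C_1(\rho+1)\le2C_1\varepsilon T.$$
By the choice of $\varepsilon$, we obtain $|X_l|\lambda^{-l}\le T2^{-(m+1)}\le T2^{-l/T}$. ∎

### Axes and centralizers

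For the rest of this section, $Q$ and $R$ are given by Lemma 3.3 and (3) with $\eta=\varepsilon/20$.

**Proposition 3.5.** *There is $j_0$ such that, for all integers $j_0\le j\le l/2$, all but $C\theta^j\lambda^l$ elements $g$ of length $l$ have the following properties. We have $N(g)>\varepsilon l$, and $g$ has an axis containing a subpath $[v,w]$ of $[o,go]$ such that:*

(i) *$v,w,gv$ occur in this order on the axis;*

(ii) *all but at most $\varepsilon j/2$ gates of $M(1,g)$ lie in $[v,w]$;*

(iii) *$[o,v]$ and $[w,go]$ have length at most $\max_{|p|\le j}\operatorname{length}[o,po]$.*

*Proof.* For each $g$, fix a geodesic $1=p_0,\dots,p_l=g$. Then $p_i'=g^{-1}p_{l-i}$ is a geodesic from $1$ to $g^{-1}$. Put $m=\lceil\varepsilon j/5\rceil$. Choose $j_0$ so large that, for $j\ge j_0$,
$$2m+4k\le\varepsilon j/2,\qquad m+k\le\varepsilon j-c_0,\qquad|Q|<\varepsilon j/20.$$

*Step 1: the first gates depend only on a short prefix.* Discard $g$ if $N(p_i)\le\varepsilon i$ or $N(p_i')\le\varepsilon i$ for some $j\le i\le l$. By Theorem 3.2 and Proposition 3.4, the number discarded is at most
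$$2\sum_{i=j}^lC\theta^i\lambda^i\nu_{l-i}=O(\theta^j\lambda^l).$$
For a remaining $g$ and $j\le i<l$, (2) shows that $M(1,p_i)$ and $M(1,p_{i+1})$ share at least $\varepsilon j-c_0$ gates. Shared gates form an initial part of both lists. Hence $M(1,g)$ and $M(1,p_j)$ have the same first $m+k$ gates. The same holds for $M(1,g^{-1})$ and $M(1,p_j')$.

*Step 2: the paths to $go$ and $g^{-1}o$ separate early.* Suppose $M(1,g)$ and $M(1,g^{-1})$ share at least $m$ gates. Then so do $M(1,p_j)$ and $M(1,p'_j)$. By Lemma 3.3(a), at least $\varepsilon j/10$ of these gates lie in both $\bigcup_{i\le j}p_iQ$ and $\bigcup_{i\le j}p_i'Q$.

Put $\delta=\varepsilon/(20|Q|)$. The set $\bigcup_{i<\delta j}p_iQ$ has at most $(\delta j+1)|Q|<\varepsilon j/10$ elements. So by (3) there are $\delta j\le i\le j$ and $i'\le j$ such that $u=p_i^{-1}p'_{i'}$ has length at most $R$. We have $i'\ge i-R$ and $i\le l-i'$. Therefore
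$$|p_i^{-1}gp_i|=|p_i^{-1}p_{l-i'}u^{-1}|\le l-2i+2R.$$
By Theorem 3.2, the number of such $g$ is at most
$$C\sum_{i\ge\delta j}\lambda^i\lambda^{l-2i+2R}=O(\lambda^{l-\delta j}).$$
Discard them too.

*Step 3: construction of the axis.* Let $v$ and $v'$ be the terminal vertices of the $(m+k)$th gates of $M(1,g)$ and $M(1,g^{-1})$ respectively. Put $w=gv'\in[o,go]$. Step 1 gives (iii).

Every gate of $M(1,g)$, except possibly the first $m+2k$ and the last $m+2k$, starts no earlier than $v$ and ends no later than $w$. Since $N(g)>2m+4k$, the vertex $v$ strictly precedes $w$, and (ii) holds.

By Step 2, the $m$th gate of $M(1,g)$ ends outside $[o,g^{-1}o]$. So the $(m+k)$th gate is disjoint from $[o,g^{-1}o]$. Lemma 2.1(a) then gives $v\in[g^{-1}o,go]$. Symmetrically, $v'\in[g^{-1}o,go]$. As $v\notin[g^{-1}o,v']$, the vertex $v'$ precedes $v$ on this path.

Thus $[g^{-1}o,go]$ passes in order through
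$$g^{-1}v,\quad g^{-1}w,\quad v,\quad w.$$
The legal path $[g^{-1}v,w]$ therefore begins with $g^{-1}[v,w]$ and ends with $[v,w]$. Its translates by powers of $g$ merge into an axis satisfying (i). ∎

**Theorem 3.6.** *All but a proportion $C\theta^l$ of the elements $g\in\mathbf B_S(l)$ satisfy $Z(g)=\langle g\rangle$ and have an axis which contains a gate and has period at least $\varepsilon l/4$.*

*Proof.* First consider elements of length exactly $l$, with $l$ large. Apply Proposition 3.5 with $j=\lfloor l/2\rfloor$. Let $g$ satisfy its conclusions, let $(p_i)$ be a geodesic from $1$ to $g$, and put $N=N(g)>\varepsilon l$. The segment $[v,w]$ contains at least $3N/4$ gates, so the period is at least $3\varepsilon l/4$.

By Lemma 2.2, $Z(g)=\langle h\rangle$ with $g=h^r$ and $r\ge1$. We count the $g$ with $r\ge2$.

The gates on the axis form a bi-infinite list, which $g$ shifts by some integer $P>0$. By Lemma 2.1(b) and (1),
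$$P=\lim_{i\to\infty}\frac{|M(v,g^iv)|}{i}=\lim_{i\to\infty}\frac{N(g^i)}i\le N+D.$$
The element $h$ shifts the list by the positive integer $P/r$. Hence $r\le c_0l+D$. Also, the number of gates $\alpha$ with $\alpha,h\alpha\in M(1,g)$ is at least
$$\frac{3N}4-\frac{N+D}2\ge\frac{\varepsilon l}4-\frac D2.$$

Put $\delta'=\varepsilon/(20c_0)$ and $l'=\lceil(1-\delta')l\rceil$. By (2) and Lemma 3.3(a), at most $\varepsilon l/10$ gates of $M(1,g)$ lie outside $U=\bigcup_{i\le l'}p_iQ$. For large $l$ we have $\varepsilon l/4-D/2>2\varepsilon l/10$. So some gate $\alpha$ has both $\alpha\in U$ and $h\alpha\in U$. By (3),
$$g=(p_{i'}\,u\,p_i^{-1})^r\qquad\text{for some }i,i'\le l'\text{ and }|u|\le R.$$
For given $i,i'$, the number of possible pairs $(p_i,p_{i'})$ is at most $\nu_{\min(i,i')}\nu_{|i-i'|}\le C\lambda^{l'}$. Summing over $i,i',u,r$ leaves $O(l^3\lambda^{(1-\delta')l})$ possibilities for $g$. This is an exponentially small proportion of the sphere.

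For the ball of radius $l$, discard the $O(\lambda^{l/2})$ elements of length less than $l/2$ and sum over the remaining spheres. ∎

## 4. Artin–Tits groups: proof of Theorem A

### Standard facts

We use the following background from [BS, BGG]. Let $\Sigma$ be the set of standard generators of $A$, called *atoms*. The Coxeter graph on $\Sigma$ is a tree. The prefix order, defined by $a\preccurlyeq b$ if $a^{-1}b$ is positive, is a lattice order, and $\Delta$ is the join of the atoms. The automorphism $\tau(g)=\Delta^{-1}g\Delta$ permutes the atoms and has order $e$.

The *simple* elements are the positive prefixes of $\Delta$. They correspond bijectively to the elements of the Coxeter group. A simple element is *proper* if it is neither $1$ nor $\Delta$. Put $\partial s=s^{-1}\Delta$. If $\mathcal L(s),\mathcal R(s)\subseteq\Sigma$ are the left and right descent sets of a simple element $s$, then for an atom $a$,
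$$a\preccurlyeq s\iff a\in\mathcal L(s),\qquad a\preccurlyeq\partial s\iff a\notin\mathcal R(s). \tag{4}$$
A simple element is proper exactly when its descent sets are nonempty proper subsets of $\Sigma$.

A pair $(s,t)$ is *left-weighted* if $\partial s\wedge t=1$. Each $x\in A$ has a unique *left normal form* $\Delta^px_1\cdots x_r$, with proper simple factors and left-weighted consecutive pairs. Put $\inf x=p$, $\ell(x)=r$ and, if $r>0$, $\iota(x)=\tau^{-p}(x_1)$. The function $\ell$ is subadditive. The element $x$ is *rigid* if $r>0$ and $\iota(x)\wedge\iota(x^{-1})=1$.

The summit length $\ell_s(x)$ is the least canonical length of a conjugate of $x$. The set $USS(x)$ consists of the conjugates of that length which are periodic under cycling, $y\mapsto\iota(y)^{-1}y\iota(y)$. As in [GV], it is *minimal* if $\ell_s(x)>1$ and, for every $y\in USS(x)$, the set
$$\{s\ne1\text{ simple}:s^{-1}ys\in USS(x)\}$$
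has exactly two minimal elements, namely $\iota(y)$ and $\iota(y^{-1})$.

We need one theorem on ultra summit sets [BGG, §3]: *if $x$ has a rigid conjugate of canonical length greater than 1, then $USS(x)$ is the set of rigid conjugates of $x$.*

### The gate structure

Let $\Gamma=A/\langle\Delta^e\rangle$ act on $V=A/\langle\Delta\rangle$, with base vertex $o=\langle\Delta\rangle$. Join $go$ to $gso$ for every proper simple $s$. Declare the turn $(gso,go,gto)$ legal if $s\wedge t=1$. These definitions do not depend on the representative $g$, because $\tau$ preserves the lattice of simple elements.

Once a representative $g$ of its first vertex is chosen, a path has vertices $gs_1\cdots s_io$ for a unique sequence of proper simple *labels* $s_i$. Changing the representative applies a power of $\tau$ to all labels. Since $s_i\partial s_i=\Delta$, the path is legal exactly when consecutive labels are left-weighted. Thus (L) is the existence and uniqueness of left normal forms, and $[o,xo]$ has length $\ell(x)$.

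Call a sequence of proper simple elements *tight* if $\mathcal R(s_i)=\mathcal L(s_{i+1})$ for all $i$. By (4), this means that every atom is a prefix of exactly one of $\partial s_i$ and $s_{i+1}$. In particular, tight sequences are left-weighted.

**Lemma 4.1.** *Any two proper simple elements are the first and last terms of a tight sequence with at least two terms.*

*Proof.* Join two nonempty proper subsets $I,J\subset\Sigma$ if some element $w$ of the Coxeter group has $\mathcal L(w)=I$ and $\mathcal R(w)=J$. This relation is symmetric, by inversion. It suffices to show that the resulting graph is connected.

Let $a\notin I$ be adjacent in the Coxeter graph to a vertex of $I$. Let $w_I$ be the longest element of the subgroup generated by $I$, and put $w=w_Ia$. We claim that
$$\mathcal L(w)=I,\qquad\mathcal R(w)=\{a\}\cup\{b\in I:b\text{ is not adjacent to }a\}. \tag{5}$$
The listed elements are clearly descents, and every descent lies in $I\cup\{a\}$. Write $\alpha_b$ for the simple roots. Two cases remain.

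- If $b\in I$ is adjacent to $a$, then $w\alpha_b$ has positive $\alpha_a$-coefficient. So $b\notin\mathcal R(w)$.
- The root $w_I\alpha_a$ is positive. It differs from $\alpha_a$, because $w_I$ negates $\sum_{b\in I}\alpha_b$, which is not orthogonal to $\alpha_a$. So $w^{-1}\alpha_a=aw_I\alpha_a$ is positive, and $a\notin\mathcal L(w)$.

This proves (5). Thus $I$ is joined to the set obtained by the *move at $a$*, which adds $a$ and removes its neighbours. These moves connect all singletons.

Fix a root of the Coxeter tree. In a given component of our graph, choose $I$ of least cardinality and, subject to that, with least total distance to the root. If a vertex of $I$ had its parent outside $I$, the move at that parent would contradict the choice of $I$. So $I$ spans a subtree.

Suppose $|I|\ge2$, and choose adjacent vertices $a\notin I$ and $b\in I$. The move at $a$ replaces $b$ by $a$. The vertex $b$ now has at least two neighbours in the set, so the move at $b$ lowers the cardinality. This is a contradiction. Hence every component contains a singleton, and the graph is connected. ∎

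Choose a tight sequence $b_1,\dots,b_k$ such that $\partial b_1$ and $b_k$ are atoms. If $e=2$, choose $b_k$ with $\tau(b_k)\ne b_k$. Let $\beta$ be the path with vertices $b_1\cdots b_io$, for $0\le i\le k$.

**Proposition 4.2.** *This is a gate structure, and $\Gamma$ has exponential growth.*

*Proof.* (G1) Let $z\in V$. For $0\le i\le k$, let $z_i$ be the element of infimum 0 with $b_1\cdots b_iz_io=z$. Both $b_1$ and $\partial b_k$ are maximal proper simple elements. So if $b_1\preccurlyeq z_0$, then the first normal form factor $\Delta\wedge z_0$ equals $b_1$, and $z\in H(\beta)$.

Suppose that $b_i\not\preccurlyeq z_{i-1}$ for some $i$. Then $b_i^{-1}z_{i-1}$ is not positive, whereas
$$b_i^{-1}z_{i-1}\Delta=\partial b_i\,\tau(z_{i-1})$$
is positive. The latter element therefore equals $z_i$, and so $\partial b_i\preccurlyeq z_i$. If $i<k$, it follows that $b_{i+1}\not\preccurlyeq z_i$. Indeed, otherwise tightness would make every atom a prefix of $z_i$, giving $\Delta\preccurlyeq z_i$.

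By induction, $b_1\not\preccurlyeq z_0$ implies $\partial b_k\preccurlyeq z_k$. The first factor of $z_k$ is then $\partial b_k$, which says that $z\in H(\bar\beta)$.

(G2) Use Lemma 4.1 to join label sequences of $\beta,\bar\beta,\beta,\beta,\bar\beta$ into one left-weighted sequence.

(G3) The stabilizer of $o$ is $\langle\Delta\rangle/\langle\Delta^e\rangle$. If $e=2$, then $\Delta\beta$ has labels $\tau(b_i)$, so $\Delta\beta\ne\beta$.

Finally, let $a,b$ be adjacent atoms. The sequences $(a,a)$ and $(ab,ba)$ can be concatenated in any order to give normal forms. So $a^2$ and $ab^2a$ generate a free monoid in $\Gamma$. ∎

Write $\bar x$ for the image of $x\in A$ in $\Gamma$.

**Proposition 4.3.** *Suppose $\bar x$ has an axis $\Lambda$ of period $t>1$ which contains a gate. Then $\ell_s(x)=t$ and $USS(x)$ is minimal. If also $Z(\bar x)=\langle\bar x\rangle$, then $Z(x)=\langle x\rangle\times\langle\Delta^e\rangle$ and $|USS(x)|=et$.*

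*Proof.* If $\ell(y)>0$, the second vertices of $[o,yo]$ and $[o,y^{-1}o]$ are $\iota(y)o$ and $\iota(y^{-1})o$. So $y$ is rigid exactly when $\bar y$ has an axis through $o$, and the period is then $\ell(y)$. By Lemma 2.2, $g^{-1}xg$ is rigid exactly when $go\in\Lambda$. The theorem quoted from [BGG] gives $\ell_s(x)=t$ and
$$g^{-1}xg\in USS(x)\iff go\in\Lambda. \tag{6}$$

Let $y\in USS(x)$, so that the axis of $\bar y$ passes through $o$. Let $s$ be a proper simple element. By (6) applied to $y$, we have $s^{-1}ys\in USS(x)$ exactly when $so$ lies on that axis. In that case (L) shows that the edge $(o,so)$ belongs to the axis. So the condition holds exactly for $s\in\{\iota(y),\iota(y^{-1})\}$. These two elements have trivial meet, so $USS(x)$ is minimal.

Now assume $Z(\bar x)=\langle\bar x\rangle$. The image of $Z(x)$ lies in $Z(\bar x)$, and $\bar x$ has infinite order. Hence $Z(x)=\langle x\rangle\times\langle\Delta^e\rangle$. By (6), $USS(x)$ is in bijection with the set of $\langle\bar x\rangle$-orbits on $\{g\in\Gamma:go\in\Lambda\}$. There are $e$ such elements $g$ for each vertex of $\Lambda$, and $\langle\bar x\rangle$ acts freely on these vertices with $t$ orbits. So $|USS(x)|=et$. ∎

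*Proof of Theorem A.* Let $\bar S$ be the image of $S$ in $\Gamma$. The map $\mathbf B_S(l)\to\mathbf B_{\bar S}(l)$ is onto. The homomorphism $A\to\mathbb Z$ sending every atom to 1 is injective on each fibre, and takes values of size $O(l)$ on $\mathbf B_S(l)$. So each fibre has $O(l)$ elements, and for $l\ge1$,
$$\text{a subset of proportion }\pi\text{ in }\mathbf B_{\bar S}(l)\text{ has preimage of proportion at most }Cl\pi. \tag{7}$$
Apply Theorem 3.6 to $\Gamma$, which is possible by Proposition 4.2, and then apply Proposition 4.3. The factor $l$ from (7) is absorbed by increasing $\theta$, and small values of $l$ by increasing $C$. ∎

## 5. The algorithm: proof of Theorem B

Let $A=B_n$, so that $\tau^2=1$. We use the usual costs, as in [GV]. Comparing two simple braids, applying $\tau$ and testing left-weightedness each take time $O(n\log n)$. The left normal form of a product of $d$ simple braids takes time $O(d^2n\log n)$ [Ep, Chapter 9].

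Precompute the *gate words*: label sequences of $\beta$ and $\bar\beta$, together with their images under $\tau$. A legal path contains a gate exactly when its labels contain one of these four words.

Given $x=\Delta^px_1\cdots x_r$ and an integer $1\le d<r/2$, define **Test($d$)** as follows.

1. Put $g=\Delta^px_1\cdots x_d$, and compute the left normal form $\Delta^{p'}u_1\cdots u_m$ of $x_{r-d+1}\cdots x_r\,g$. Write
$$y=g^{-1}xg=\Delta^{p'}\tau^{p'}(x_{d+1})\cdots\tau^{p'}(x_{r-d})\,u_1\cdots u_m=:\Delta^{p'}y_1\cdots y_t.$$
2. Form the word $\mathbf w=(\tau^{p'}(y_1),\dots,\tau^{p'}(y_t),y_1,\dots,y_t)$. Check that $t>1$ and that consecutive letters are left-weighted.
3. Check that $\mathbf w$ contains a gate word.
4. Check that no cyclic shift of $\mathbf w$ by $1,\dots,t-1$ places equals $\mathbf w$ or $\tau(\mathbf w)$.

The algorithm runs Test($\lfloor\sqrt r\rfloor$) and, if that fails, Test($\lfloor r/3\rfloor$). If either passes, it outputs $\{x,\Delta^2\}$. If both fail, or if $r<5$, it runs the general centralizer algorithm of [FG].

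**Correctness.** If check 2 passes, then $y$ is rigid, and the periodic repetition of $\mathbf w=(w_1,\dots,w_{2t})$ labels an axis of $\bar y$ through $o$, of period $t$. Check 3 certifies that this axis contains a gate.

An element of $\Gamma$ sending $o$ to the vertex $i$ steps along the axis has the form $w_1\cdots w_i\Delta^{\kappa}$, with $\kappa\in\{0,1\}$. It shifts the axis exactly when the cyclic shift of $\mathbf w$ by $i$ places equals $\tau^\kappa(\mathbf w)$. By Lemma 2.2, check 4 is therefore equivalent to $Z(\bar y)=\langle\bar y\rangle$. Proposition 4.3 shows that the output is correct.

**Cost.** Step 1 takes time $O((r+d^2)n\log n)$. Since $t\le r$, checks 2–4 need $O(r)$ operations on simple braids, using Knuth–Morris–Pratt string matching [KMP]. So the two tests cost $O(rn\log n)$ and $O(r^2n\log n)$.

**Success rate.** Put $c_3=\max_{s\in S}\ell(s)$. Suppose that $l/2\le|\bar x|\le l$, that $Z(\bar x)=\langle\bar x\rangle$, and that $\bar x$ satisfies Proposition 3.5 for some $j_0\le j\le l/4$. Then $r\ge N(\bar x)>\varepsilon l/2$. We claim that, for large $l$, Test($d$) passes whenever $c_3j\le d<r/2$.

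Let $v_0,\dots,v_r$ be the vertices of $[o,xo]$. By (iii) and subadditivity of $\ell$, the path $[v_d,v_{r-d}]$ lies in $[v,w]$. By (i), the axis passes in order through $v_d$, $v_{r-d}$ and $xv_d$. Read from the representative $g$ of $v_d$, one period of the axis therefore has labels
$$x_{d+1},\dots,x_{r-d},\ \tau^{p'}(u_1),\dots,\tau^{p'}(u_m).$$
So $\mathbf w$ labels two periods, and check 2 passes. By (i) and (ii), the axis contains a gate no longer than one period, so check 3 passes. Check 4 passes because $Z(\bar x)=\langle\bar x\rangle$. This proves the claim.

For a sufficiently small constant $c>0$, we may take $j=\lfloor c\sqrt l\rfloor$ for the first test and $j=\lfloor cl\rfloor$ for the second. Proposition 3.5, Theorems 3.2 and 3.6, and (7) bound the failing proportion by $Cl\theta^j$. Adjusting the constants proves Theorem B. ∎

## 6. Acylindrically hyperbolic groups: proof of Theorem C

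We first state the results we use. By [DGO, §6], $G$ contains nonabelian free subgroups, and it has a loxodromic WPD element $f$ whose maximal virtually cyclic overgroup is $E=\langle f\rangle\times K$. For $g\notin E$, the group $E\cap gEg^{-1}$ is finite, and hence equals $K$. Thus $\Gamma=G/K$ has exponential growth and acts transitively on $V=G/E$. Only its identity fixes two distinct points.

Nearest-point projections between the translates of an $E$-orbit satisfy the projection axioms ([BBF], [DGO, §4.5]). By [BBFS, Theorem 4.1], a bounded equivariant modification satisfies the strong projection axioms. This gives $\Gamma$-invariant numbers $d_Y(X,Z)$, defined for $X,Z\in V\setminus\{Y\}$, which are symmetric and satisfy the triangle inequality. Since projections are bounded sets and $f$ is loxodromic,
$$d_E(X,f^iZ)\to\infty\quad\text{as }i\to\infty,\qquad\text{for all }X,Z\ne E. \tag{8}$$

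Fix a sufficiently large $T$, so that in particular $d_Y(X,X)\le T$ always holds. Join $X\ne Z$ by an edge if no $Y$ has $d_Y(X,Z)>T$. Then the following hold.

- **(P1)** [BBFS, Proposition 2.3 and Lemma 3.1] For $X\ne Z$, the points $X$, $Z$ and all $Y$ with $d_Y(X,Z)>T$ form a finite path from $X$ to $Z$, called the *standard path*. If $Y_0,Y_1,Y_2$ occur on it in this order, then $d_{Y_1}(Y_0,Y_2)=d_{Y_1}(X,Z)$.
- **(P2)** [BBFS, Lemma 2.4] If a path $X_0,\dots,X_m$ has $d_{X_i}(X_{i-1},X_{i+1})>T$ for $0<i<m$, then its vertices are distinct and occur in this order on the standard path from $X_0$ to $X_m$.

Declare the turn $(X,Y,Z)$ legal if $d_Y(X,Z)>T$. We check that this gives a gate structure.

(L) Standard paths are legal by (P1). By (P2), a legal path is a subsequence of the standard path with the same endpoints. If it skipped a vertex $Y$ between $X_i$ and $X_{i+1}$, then (P1) would give $d_Y(X_i,X_{i+1})>T$, contradicting adjacency.

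(G2) By transitivity and (8), any two legal paths of positive length can be concatenated after translating the second, with $d_Y$ as large as we like at the junction $Y$. So there is a legal path $\beta=(X,Y,Z)$ with $d_Y(X,Z)>2T$, and it satisfies (G2).

(G1) Clearly $Y\in H(\beta)$. For $U\ne Y$, the triangle inequality gives $d_Y(X,U)>T$ or $d_Y(Z,U)>T$. So $Y$ lies on $[X,U]$ or on $[Z,U]$. By (L), $U\in H(\beta)\cup H(\bar\beta)$.

(G3) This holds because only the identity fixes two distinct vertices.

Theorems 3.2 and 3.6 therefore apply to $\Gamma$. The map $\mathbf B_S(l)\to\mathbf B_{\bar S}(l)$ is onto, with fibres of size at most $|K|$. Also, $Z(\bar g)=\langle\bar g\rangle$ implies $Z(g)\subseteq\langle g\rangle K$. Both parts of Theorem C follow. ∎
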